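\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref,microtype}
\hypersetup{colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\dep}{\operatorname{dep}}
\title{A Subexponential-Time Algorithm That Beats One Half\\ for Maximum Acyclic Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We show that Maximum Acyclic Subgraph has a constant approximation ratio above $1/2$ in subexponential time. For every $\nu\in(0,1/2]$, our algorithm achieves ratio $1/2+\Omega(\nu/\log(1/\nu))$ on $n$-vertex digraphs in time $2^{O_\nu(n^\nu)}$. We also find nearly optimal orderings of nearly acyclic digraphs in subexponential time, and we lower the exponent of the subexponential algorithm for $(1-\varepsilon)$-satisfiable unique games from $O(\varepsilon^{1/3})$ to $O(\varepsilon\log(1/\varepsilon))$.
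\end{abstract}
\thispagestyle{empty}
\newpage
\tableofcontents
\thispagestyle{empty}
\newpage
\setcounter{page}{1}

\section{Introduction}\label{sec:introduction}
We ask how much time is needed to order the vertices of a digraph better than a random ordering does. In \emph{Maximum Acyclic Subgraph} (MAS), the input is a digraph with nonnegative arc weights, and the goal is a linear order of the vertices that maximizes the weight of the forward arcs. The backward arcs form a \emph{feedback arc set}. A uniformly random order makes each arc forward with probability $1/2$, so it has approximation ratio $1/2$.

The known improvements on this ratio vanish as the instance grows. Charikar, Makarychev, and Makarychev obtained $1/2+\Omega(1/\log n)$ in polynomial time on $n$-vertex digraphs~\cite{CMM07}. One can also split the vertices at random into $r$ groups and order each group optimally by dynamic programming, which gives $1/2+1/(2r)$ in time $2^{O(n/r)}$. Neither method gives a constant improvement in time $2^{o(n)}$. For polynomial time there is an explanation. Under the Unique Games Conjecture~\cite{Kho02}, for every $\varepsilon>0$ it is NP-hard to distinguish digraphs in which a $1-\varepsilon$ fraction of the weight can be made forward from digraphs in which at most $1/2+\varepsilon$ can~\cite{GHMRC11}.

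This hardness leaves room for \emph{subexponential} algorithms. Arora, Barak, and Steurer solved nearly satisfiable unique games in time $2^{n^\nu}$ for small constant $\nu$~\cite{ABS15}. Their work left open which of the problems that are hard under the conjecture become easier in subexponential time. Hopkins, Schramm, and Trevisan later showed that linear programs of subexponential size beat the random assignment for Max Cut~\cite{HST20}. These methods do not apply directly to orderings. A vertex has $n$ possible positions, and an arc imposes a comparison between positions, which is far from a bijection. Nor can the positions be grouped into a constant number of blocks: there are acyclic digraphs on which every such grouping has negligible advantage over the random order~\cite{CMM07,GHMRC11}. To our knowledge, it has remained open whether any constant ratio above $1/2$ is achievable in time $2^{o(n)}$.

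We resolve this question: time $2^{n^\nu}$ suffices for every constant $\nu>0$.

We first fix the conventions. The input $G=(V,E,w)$ is a loopless digraph with $|V|=n$ and nonnegative rational weights $w_e$ that sum to one. There is no restriction on the degrees. The \emph{value} of an ordering is the weight of its forward arcs, and $\opt(G)$ is the largest value. Our algorithms are randomized. Running times are in expectation and suppress a factor polynomial in the input length.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $0<\nu\le1/2$, there is an algorithm that runs in time $2^{O_\nu(n^\nu)}$ and returns an ordering of expected value at least
\[
 \left(\frac12+\frac{c\,\nu}{\log(1/\nu)}\right)\opt(G).
\]
\end{theorem}
Under the Unique Games Conjecture and the randomized Exponential Time Hypothesis, the hardness result of~\cite{GHMRC11} rules out every fixed ratio above $1/2$ in time $2^{n^{o(1)}}$. Under these assumptions, the advantage must therefore tend to zero with $\nu$.

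When the digraph is nearly acyclic, we can make nearly all arcs forward.
\begin{theorem}\label{thm:robust}
For every $0<\nu\le1/2$ and $\varepsilon>0$, there is an algorithm that runs in time $2^{O_{\varepsilon,\nu}(n^\nu)}$ and, whenever $\opt(G)\ge1-\varepsilon$, returns an ordering of expected value at least $1-O_\nu(\varepsilon^{\nu/240})$.
\end{theorem}
The best known polynomial-time guarantee in this regime is $1-O(\varepsilon\log n\log\log n)$~\cite{Sey95,ENSS98}, which is vacuous for constant $\varepsilon$. Theorem~\ref{thm:robust} removes the dependence on $n$. It does not give a constant-factor approximation for the minimum feedback arc set.

The proof of Theorem~\ref{thm:main} also yields a faster algorithm for unique games. In a \emph{unique game}, each vertex takes a label in $[q]\coloneqq\{1,\ldots,q\}$, and each weighted arc requires the labels of its endpoints to correspond under a given permutation.
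\begin{theorem}\label{thm:ug}
For every $0<\nu\le1/2$ and $\varepsilon>0$, there is an algorithm that runs in time $\exp(O_{\varepsilon,\nu}(n^\nu\log^2(nq)))$ and has the following guarantee. Given a unique game in which some labeling violates weight at most $\varepsilon$, it returns a labeling whose expected violated weight is
\[
 O\!\left(\left(\frac{\varepsilon\log(1/\nu)}{\nu}\right)^{1/3}\right).
\]
\end{theorem}
Thus an exponent $\nu=O(\varepsilon\log(1/\varepsilon))$ suffices to satisfy $99\%$ of the weight. The best earlier exponent that we know for this task is $O(\varepsilon^{1/3})$~\cite{ABS15,Ste10,BRS11}.

\subsection{Technical overview}\label{sec:overview}
For Theorem~\ref{thm:main}, it is enough to handle $\opt(G)\ge1-\varepsilon$ with $\varepsilon$ small, because the random order already has ratio above $1/2$ on all other inputs. We solve a Sherali--Adams relaxation of level about $n^\nu$. It supplies a random position $X_v\in[n]$ for each vertex, with a joint distribution on every small set of vertices, such that $X_u<X_v$ is likely for a typical arc $(u,v)$.

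\paragraph{Reweighting and walks of logarithmic length.}
Our starting point is Yoshida's sublinear-query tester for 2SAT~\cite{Yos26}. Faced with an instance on which random walks behave badly, that tester reweights the constraints, under the control of a potential that keeps a constant share of the relevant weight. Its analysis then uses two facts about walks of length $O(\log n)$. The squared Hellinger variation of their endpoint distributions can be charged to an entropy budget of $\log n$. Moreover, a small constant defect in each step costs only a small power of $n$ over the whole walk.

We follow this plan with a different target. Yoshida's weights make the walk nearly stationary; ours make it spread out. The small power of $n$, which multiplies the number of queries in~\cite{Yos26}, becomes the level of our relaxation. We do not invoke any lemma of~\cite{Yos26}, and the proofs below can be read without it.

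\paragraph{Comparing quantiles.}
Suppose that each vertex draws its position independently from its marginal distribution. Let $U_v\in[0,1]$ be the quantile of $X_v$ within its own marginal. We show that an arc $(u,v)$ becomes forward with probability at least
\[
 \frac12+\frac12\,\E|U_u-U_v|-2\Pr[X_u\ge X_v]
\]
(Lemma~\ref{lem:advantage}). So independent rounding gains an advantage unless the quantiles are strongly correlated along arcs. This estimate does not depend on the number of positions, and it is the step that lets us treat orderings.

\paragraph{Ruling out strong correlation.}
After we condition on the positions of about $n^\nu$ random vertices, the positions of two random vertices are nearly independent. On the other hand, correlation $1-\eta$ along arcs implies correlation about $(1-\eta)^T$ between the ends of a $T$-step walk in the underlying undirected graph. For $T=O(\log n)$, this is $n^{-O(\eta)}$. The two statements are incompatible if $\eta$ is small and the walk has spread over an $n^{-\nu/4}$ fraction of the graph (Theorem~\ref{thm:correlation}). It remains to arrange that walks spread.

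\paragraph{Choosing weights on which walks spread.}
We maintain a density $f$ on the vertices and multiply the weight of each arc by the harmonic mean of $f$ at its endpoints. If a walk fails to spread, one of its endpoint densities $g$ varies little along arcs compared with its entropy. We then replace $f$ at random by a multiple of $f\chi$ or of $f(1-\chi)$, where $\chi$ is proportional to $g^2$. The expected loss of arc weight is bounded by the squared Hellinger variation of $\chi$. It is a small multiple of $1/\log n$ times the expected decrease in entropy. Since the entropy can decrease by at most $\log n$ in total, a constant share of the weight survives (Theorem~\ref{thm:weights}).

Only at the end do we turn the random density into a partition of the vertices. The recursive decomposition of~\cite{ABS15} cuts edges at each of about $1/\nu$ levels and pays a square root, as in Cheeger's inequality, each time. With reweighting, the squared losses add, and the square root is paid once. This is why our bounds are nearly linear in $\nu$ instead of cubic.

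\paragraph{Nearly acyclic digraphs.}
For Theorem~\ref{thm:robust}, we confine each vertex to a narrow window around the median of its position. An arc whose two windows are disjoint and correctly ordered is settled. Along every other arc, the two positions tend to fall on the same side of their respective medians. The correlation bound then shows that the unsettled arcs can be broken into much smaller pieces at little cost. To recurse inside the windows, we replace the positions by the coordinatewise median of several independent copies. This operation concentrates the marginals and preserves strict inequalities.

\subsection{Related work}\label{sec:related}
Berger and Shor obtained the ratio $1/2+\Omega(1/\sqrt d)$ for unweighted MAS with maximum degree $d$~\cite{BS90}. Bhangale and Khot proved that ratios above $2/3$ are NP-hard~\cite{BK19}, and a recent preprint proves that every constant factor is NP-hard for directed feedback vertex set~\cite{OAI26}. Charikar, Makarychev, and Makarychev showed that the Sherali--Adams hierarchy has integrality gap $2-\varepsilon$ for MAS after $n^{\gamma(\varepsilon)}$ rounds~\cite{CMM09}. Theorem~\ref{thm:main} uses a relaxation on positions and addresses the other order of quantifiers, in which the exponent is fixed first.

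The closest earlier algorithm is that of Hopkins, Schramm, and Trevisan for Max Cut and unique games~\cite{HST20}. It combines a graph decomposition in the style of~\cite{ABS15,Ste10} with conditioning and independent rounding, and we keep this outline. The conditioning argument in Lemma~\ref{lem:conditioning} comes from~\cite{BRS11,RT12}. Our use of many walks with a common start, in place of a positive semidefinite constraint, follows O'Donnell and Schramm~\cite{OS19} and~\cite{HST20}. Lemma~\ref{lem:peeling} is the small-set argument of~\cite{ABS15}, and Lemma~\ref{lem:partition} uses the rounding of Kleinberg and Tardos~\cite{KT02}. We include proofs of all these steps. Our contributions are the quantile estimate, the reweighting in Theorem~\ref{thm:weights}, and the recursion on median windows.

The entropy estimate in~\cite{Yos26} is credited there to an earlier manuscript of Yoshida. Fei and Rubinfeld used relative entropy to show that walks of logarithmic length suffice for testing bipartiteness~\cite{FR26}. Our random density is a localization process in the sense of Chen and Eldan~\cite{CE22}. The relation between entropy and the decay of collision probabilities is standard in the study of logarithmic Sobolev inequalities~\cite{DS96,GMT06}.

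\paragraph{Organization.}
Section~\ref{sec:preliminaries} sets up walks, local distributions, and quantiles. Section~\ref{sec:weights} constructs the weights and the partition. Section~\ref{sec:correlation} bounds correlation along arcs when walks spread. Section~\ref{sec:algorithm} combines these results to prove Theorems~\ref{thm:main} and~\ref{thm:ug}. Section~\ref{sec:robust} proves Theorem~\ref{thm:robust}.

\section{Preliminaries}\label{sec:preliminaries}
Logarithms are natural. The parameters $\nu,\varepsilon,\alpha,\delta,\omega$ are constants, and we assume that $n$ is sufficiently large in terms of them. Smaller instances are solved by exhaustive search. Terms $o(1)$ tend to zero with $n$, uniformly over inputs.

In a sum over arcs $e$, the letters $u,v$ denote the tail and head of $e$. We write $e\ni x$ if $x$ is either endpoint. Parallel arcs are allowed. Define a probability distribution on $V$ by
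\begin{equation}\label{eq:mu}
 \mu(x)\coloneqq\frac14\sum_{e\ni x}w_e+\frac1{2n}.
\end{equation}
For nonempty $S\subseteq V$, let $\mu_S$ be $\mu$ conditioned on $S$.

\subsection{Networks and walks}
A \emph{network} $(\rho,c)$ consists of a probability distribution $\rho$ on $V$ and conductances $c_e\ge0$ such that
\[
 d(x)\coloneqq\sum_{e\ni x}c_e\le\rho(x)/2\qquad(x\in V).
\]
We regard it as living on the support of $\rho$. Its walk ignores arc directions: from $x$, it crosses each incident arc $e$ with probability $c_e/\rho(x)$, and otherwise stays at $x$. The transition operator $P$ is self-adjoint on $L^2(\rho)$. Its spectrum lies in $[0,1]$, because the walk stays with probability at least $1/2$. The \emph{energy} of a function $g$ is
\[
 \cE(g)\coloneqq\ip{g}{(I-P)g}_\rho=\sum_ec_e(g_u-g_v)^2.
\]

Let $g_{x,t}(y)\coloneqq P^t(x,y)/\rho(y)$ be the endpoint density of a $t$-step walk from $x$, and let $N_t(x)\coloneqq\E_\rho g_{x,t}^2\ge1$. Reversibility gives $g_{x,t+1}=Pg_{x,t}$, and $I-P^2\succeq I-P$. Hence
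\begin{equation}\label{eq:decay}
 \E_\rho g_{x,t}=1,\qquad N_0(x)=\frac1{\rho(x)},\qquad
 0\le\cE(g_{x,t})\le N_t(x)-N_{t+1}(x).
\end{equation}
We call the network \emph{$T$-spread} if $N_T(x)\le n^{\nu/4}$ for every $x$ in the support of $\rho$.

Write $H(\rho)\in[0,\log n]$ for Shannon entropy. For $g\ge0$, put $\Ent_\rho(g)\coloneqq\E_\rho[g\log g]-(\E_\rho g)\log\E_\rho g\ge0$. If $g\ge0$, $\E_\rho g\le1$, and $N\coloneqq\E_\rho g^2>0$, then
\begin{equation}\label{eq:entropy}
 \Ent_\rho(g^2)\ge N\log N.
\end{equation}
Indeed, under the distribution $\pi\coloneqq\rho g^2/N$, Jensen's inequality gives $\E_\pi\log g\ge-\log\E_\pi[1/g]\ge\log N$, and $\Ent_\rho(g^2)=N(2\E_\pi\log g-\log N)$.

\subsection{Local distributions}
A \emph{family of level $r$} with labels in $[q]$ specifies a joint distribution of labels $(X_v)_{v\in A}$ for every set $A$ of at most $r$ vertices, consistently under taking marginals. Let $\varepsilon_e$ be the probability that the labels violate $e$. For MAS we take $q=n$, and the arc $(u,v)$ is violated if $X_u\ge X_v$. Minimizing $\sum_ew_e\varepsilon_e$ over families of level $r$ is a linear program of size $(nq)^{O(r)}$~\cite{SA90}. Its optimum is at most the weight violated by any labeling. We assume $q\ge2$ and set
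\[
 k\coloneqq\lceil n^\nu\log q\rceil.
\]

Let $\dep(x,y)$ be the $\ell_1$ distance between the law of $(X_x,X_y)$ and the product of its marginals; the case $x=y$ is included. For a distribution $\rho$ on vertices, define
\[
 \Delta(\rho)\coloneqq\bigl(\E_{x,y\sim\rho}\dep(x,y)^2\bigr)^{1/2},
\]
where $x,y$ are independent. To \emph{condition with respect to $\rho$}, choose $j$ uniformly from $\{0,\ldots,k-1\}$, draw $j$ independent vertices from $\rho$, sample their labels from the family, and condition all local distributions on these labels. The level drops by at most $k$.

\begin{lemma}\label{lem:conditioning}
Condition a family of level at least $2k+1$ with respect to $\rho$. The new violation probabilities $\varepsilon_e'$ satisfy $\E\varepsilon'_e=\varepsilon_e$, and the new family satisfies $\E\Delta(\rho)\le\sqrt2\,n^{-\nu/2}$.
\end{lemma}
\begin{proof}
The first claim is the law of total probability. For the second, draw $x,v_1,\ldots,v_k$ independently from $\rho$. The chain rule for mutual information gives
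\[
 \sum_{j=0}^{k-1}I(X_x;X_{v_{j+1}}\mid X_{v_1},\ldots,X_{v_j})\le\log q.
\]
So in the conditioned family, two independent vertices from $\rho$ have expected mutual information at most $(\log q)/k\le n^{-\nu}$. Pinsker's inequality gives $\E\Delta(\rho)^2\le2n^{-\nu}$.
\end{proof}

\subsection{Quantiles}\label{sec:quantiles}
Given a family with labels in $[n]$, let the variables $\xi_v$ be uniform in $[0,1)$, independent of each other and of the labels. Put $\widetilde X_v\coloneqq X_v-\xi_v$, and let $F_v$ be its distribution function, which is continuous. The \emph{quantile} of $v$ is
\[
 U_v\coloneqq F_v(\widetilde X_v).
\]
It is uniform in $[0,1]$. For an integer $x$, the events $\{X_v\le x\}$ and $\{U_v\le F_v(x)\}$ agree up to a null set. Also, $X_u<X_v$ implies $\widetilde X_u<\widetilde X_v$.

\section{Entropy-Controlled Arc Weights}\label{sec:weights}
This section constructs random arc weights on which walks of logarithmic length spread, while retaining most of the weight in expectation (Theorem~\ref{thm:weights}). We first bound the cost of one reweighting step, then iterate it, and finally convert the result into a partition.

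For $a,b\ge0$, put $h(a,b)\coloneqq ab/(a+b)$, with $h(0,0)\coloneqq0$. Thus
\begin{equation}\label{eq:harmonic}
 h(a,b)\le\min\{a,b\}\le2h(a,b),\qquad
 a+b-4h(a,b)=\frac{(a-b)^2}{a+b}\ge0.
\end{equation}
Here and below, a fraction $0/0$ is zero. For $f:V\to\mathbb R_{\ge0}$, define
\[
 \rho^f(x)\coloneqq\mu(x)f_x,\qquad
 c^f_e\coloneqq\frac{w_e}8\,h(f_u,f_v),\qquad
 C(f)\coloneqq\sum_ec^f_e.
\]
The functional $C$ is homogeneous of degree one, and $C(\mathbf 1)=1/16$. We call $f$ a \emph{density} if $\E_\mu f=1$. In that case~\eqref{eq:mu} shows that $f\le2n$ and that $(\rho^f,c^f)$ is a network.

\subsection{The cost of one split}
Let $f$ be a density, and let $\chi:V\to[0,1]$ have $p\coloneqq\E_{\rho^f}\chi\in(0,1)$. To \emph{split $f$ by $\chi$}, replace it by $f'=f\chi/p$ with probability $p$, and by $f'=f(1-\chi)/(1-p)$ otherwise. Then $f'$ is a density and $\E f'=f$. The next lemma compares the weight lost with the entropy spent.

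\begin{lemma}\label{lem:split}
Write $\rho=\rho^f$, and let $\cE$ be the energy in $(\rho^f,c^f)$. Then
\[
 H(\rho)-\E H(\rho^{f'})\ge\Ent_\rho(\chi).
\]
If $\chi\le1/2$, then also $C(f)-\E C(f')\le4\,\cE(\sqrt\chi)$.
\end{lemma}
\begin{proof}
Draw $x\sim\rho$ and toss a coin with bias $\chi_x$. The distribution $\rho^{f'}$ is the law of $x$ given the coin. So the expected decrease in entropy is their mutual information, which equals $\Ent_\rho(\chi)+\Ent_\rho(1-\chi)$. This proves the first claim.

By homogeneity, $\E C(f')=C(f\chi)+C(f(1-\chi))$. Fix an arc with $a\coloneqq f_u>0$ and $b\coloneqq f_v>0$; other arcs contribute nothing. Put $s\coloneqq a/(a+b)$, so that $(1-s)a=sb=h(a,b)$. For $x,y\ge0$, direct expansion gives
\[
 (1-s)^2ax+s^2by-h(ax,by)
 =\frac{((1-s)ax-sby)^2}{ax+by}
 \le h(a,b)\,\frac{(x-y)^2}{x+y},
\]
where we used $ax+by\ge h(a,b)(x+y)$. Add this inequality for $(x,y)=(\chi_u,\chi_v)$ and for $(x,y)=(1-\chi_u,1-\chi_v)$. Since $(1-s)^2a+s^2b=h(a,b)$ and $2-\chi_u-\chi_v\ge\chi_u+\chi_v$, we get
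\begin{align*}
 h(a,b)-h(a\chi_u,b\chi_v)-h(a(1-\chi_u),b(1-\chi_v))
 &\le2h(a,b)\,\frac{(\chi_u-\chi_v)^2}{\chi_u+\chi_v}\\
 &\le4h(a,b)\bigl(\sqrt{\chi_u}-\sqrt{\chi_v}\bigr)^2.
\end{align*}
Multiply by $w_e/8$ and sum over arcs.
\end{proof}

\subsection{Splitting until walks spread}
Fix $0<\alpha<1$, which will bound the total loss. Set
\begin{equation}\label{eq:T}
 \beta\coloneqq\frac{\alpha}{25\log n},\qquad
 T\coloneqq\text{the least power of two with }T\ge\beta^{-1}\log(12/\nu).
\end{equation}
A walk that fails to spread in $T$ steps provides a cheap split.

\begin{lemma}\label{lem:witness}
Suppose a network $(\rho,c)$ is not $T$-spread, and $\rho\ge n^{-3}$ on its support. In polynomial time we can find an integer-valued function $g:V\to[0,n^3]$ with
\[
 \Ent_\rho(g^2)\ge1,\qquad\cE(g)\le6\beta\Ent_\rho(g^2).
\]
\end{lemma}
\begin{proof}
Take $x$ with $N_T(x)>n^{\nu/4}$, and abbreviate $N_t=N_t(x)$. If $N_{t+1}<N_t^{1-\beta}$ held for every $t<T$, then $\log N_T\le e^{-\beta T}\cdot3\log n\le(\nu/4)\log n$, a contradiction. So some $t<T$ has $N_{t+1}\ge N_t^{1-\beta}$. Put $N\coloneqq N_t$. By~\eqref{eq:decay},
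\[
 N>n^{\nu/4},\qquad\cE(g_{x,t})\le N(1-N^{-\beta})\le\beta N\log N.
\]

Let $g\coloneqq\lfloor g_{x,t}\rfloor$, extended by zero outside the support. The rounding serves only to keep numbers short. We have $g\le n^3$, $\E_\rho g\le1$, and $g^2\ge g_{x,t}^2-2g_{x,t}$. Hence $\E_\rho g^2\ge N-2$. Since $n$ is large, \eqref{eq:entropy} gives $\Ent_\rho(g^2)\ge\frac12N\log N\ge1$. Finally, $\sum_ec_e\le1/4$ and $\beta N\log N\ge1$, so
\[
 \cE(g)\le2\cE(g_{x,t})+2\sum_ec_e\le3\beta N\log N\le6\beta\Ent_\rho(g^2).\qedhere
\]
\end{proof}

\begin{theorem}[Weights on which walks spread]\label{thm:weights}
In expected polynomial time we can sample a random density $f$ such that $(\rho^f,c^f)$ is always $T$-spread, and
\[
 \E f_x=1\quad(x\in V),\qquad\E C(f)\ge\frac1{16}-\alpha.
\]
\end{theorem}
\begin{proof}
Start from $f=\mathbf 1$ and repeatedly apply the first applicable rule.
\begin{enumerate}
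\item If some vertex $x$ has $0<\rho^f(x)<n^{-3}$, split by the indicator of $\{x\}$.
\item If the network is not $T$-spread, split by $\chi\coloneqq g^2/(2n^6)$, with $g$ from Lemma~\ref{lem:witness}.
\item Stop and output $f$.
\end{enumerate}
The support never grows, and the first rule shrinks it. So that rule is applied at most $n$ times. Each application decreases $C$ in expectation by $d(x)\le n^{-3}$, and it does not increase $H(\rho^f)$ in expectation.

For the second rule, Lemma~\ref{lem:split} shows that $H(\rho^f)$ decreases in expectation by at least $\Ent_{\rho^f}(\chi)\ge1/(2n^6)$. It also shows that $C$ decreases in expectation by at most
\[
 4\,\cE(\sqrt\chi)\le24\beta\Ent_{\rho^f}(\chi).
\]
Hence the potential $C(f)-24\beta H(\rho^f)$ does not decrease in expectation under this rule.

From any state, the expected number of remaining steps is at most $n+2n^6\log n$. The process therefore stops almost surely, and its number of steps has an exponential tail on a polynomial scale. At all times, $f$ is proportional to a product with one factor per step, and each factor has $O(\log n)$-bit rational values. So the expected running time is polynomial.

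Both $f$ and the potential are bounded, so optional stopping applies. It gives $\E f=\mathbf 1$ for the output and, since $H\ge0$,
\[
 \E C(f)\ge\frac1{16}-24\beta\log n-n^{-2}\ge\frac1{16}-\alpha.\qedhere
\]
\end{proof}

\subsection{From weights to a partition}
We build a partition of $V$ in rounds. In each round, sample a fresh density $f$ from Theorem~\ref{thm:weights} and an independent uniform threshold $\theta\in[0,2n]$. The unassigned vertices $x$ with $f_x>\theta$ form a new part, and we call $f$ the \emph{density of the part}. An unassigned vertex is taken with probability $1/(2n)$ in each round, so the expected number of rounds is $O(n\log n)$. An arc is \emph{internal} if its endpoints lie in the same part. In that case, let $f^{(e)}$ denote the density of this part.

\begin{lemma}\label{lem:partition}
The expected weight of arcs that are not internal is at most $8\sqrt\alpha$. Moreover, for any nonnegative functions $\psi_e$ of a density,
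\[
 4\,\E\sum_ec^f_e\psi_e(f)
 \le\E\sum_{e\text{ internal}}w_e\psi_e(f^{(e)})
 \le16\,\E\sum_ec^f_e\psi_e(f),
\]
where $f$ is distributed as in Theorem~\ref{thm:weights}.
\end{lemma}
\begin{proof}
Consider the first round that takes an endpoint of $e$. The arc is internal exactly when this round takes both endpoints. Therefore
\[
 \E\bigl[\mathbf 1_{\{e\text{ internal}\}}\psi_e(f^{(e)})\bigr]
 =\frac{\E[\min\{f_u,f_v\}\psi_e(f)]}{\E\max\{f_u,f_v\}}.
\]
The denominator lies in $[1,2]$, so the two-sided bound follows from~\eqref{eq:harmonic}. Taking $\psi_e=1$ shows that $e$ fails to be internal with probability at most $\E|f_u-f_v|$. By Cauchy--Schwarz and~\eqref{eq:harmonic},
\[
 \Bigl(\sum_ew_e\E|f_u-f_v|\Bigr)^2
 \le2\sum_ew_e\E\frac{(f_u-f_v)^2}{f_u+f_v}
 =4-64\,\E C(f)\le64\alpha.\qedhere
\]
\end{proof}

\section{Correlation Along Walks}\label{sec:correlation}
We show that, on a spread network, nearly independent labels cannot be strongly correlated along arcs. To cover unique games as well as orderings, we allow vector-valued functions of the labels and an orthogonal matrix on each arc.

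In this section, $T$ is any power of two, $(\rho,c)$ is a $T$-spread network, and we are given a family of level at least $k+1$ on the support of $\rho$. Fix $\eta$ and define an error term $\Gamma(\rho)$ by
\begin{equation}\label{eq:eta}
 0<\eta\le\min\left\{\frac12,\frac{\nu\log n}{16T}\right\},\qquad
 \Gamma(\rho)\coloneqq n^{\nu/4}\Delta(\rho)+\frac{2Tn^{\nu/8}}k.
\end{equation}
If $T=O(\log n)$ and the family was obtained by conditioning with respect to $\rho$, then Lemma~\ref{lem:conditioning} gives
\begin{equation}\label{eq:error}
 \E\,\Gamma(\rho)=o(1).
\end{equation}

\begin{theorem}\label{thm:correlation}
For each vertex $x$, let $Y_x\in\mathbb R^D$ be a function of $X_x$ with $\E Y_x=0$ and $\|Y_x\|\le B$. For each arc $e$, let $O_e$ be an orthogonal $D\times D$ matrix. Then
\[
 \sum_ec_e\,\E\|Y_u-O_eY_v\|^2
 \ge\eta\Bigl(\sum_x\rho(x)\,\E\|Y_x\|^2-B^2\Gamma(\rho)\Bigr).
\]
\end{theorem}
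\begin{proof}
Associate a matrix with each step of the walk. Crossing $e$ from tail to head gives $O_e$, crossing it in the other direction gives $O_e^{-1}$, and staying gives the identity. The matrix of a walk is the product over its steps, from left to right. For a $t$-step walk from $x\sim\rho$ with endpoint $y$ and matrix $O$, define
\[
 m_t\coloneqq\E\ip{Y_x}{OY_y},
\]
where the labels are drawn from the local distribution on $\{x,y\}$. Then $m_0=\sum_x\rho(x)\E\|Y_x\|^2\le B^2$, and $|m_t|\le m_0$ by Cauchy--Schwarz and stationarity. Also,
\[
 m_0-m_1=\sum_ec_e\,\E\|Y_u-O_eY_v\|^2.
\]
The claim is immediate if $m_1\le(1-\eta)m_0$. So assume $m_1>(1-\eta)m_0$, which implies $m_0>0$. We will prove $m_0\le B^2\Gamma(\rho)$, so that the right-hand side of the claim is nonpositive.

We first bound $m_T$ from below by repeated doubling. Draw $x\sim\rho$ and run $k$ independent $t$-step walks from $x$, with endpoints $y_i$ and matrices $O_i$. Draw the labels of $x,y_1,\ldots,y_k$ from their local distribution, and put $\overline Y\coloneqq k^{-1}\sum_iO_iY_{y_i}$. Then $m_t=\E\ip{Y_x}{\overline Y}$. Reversing one of two distinct walks and appending the other gives a stationary walk of length $2t$. Hence
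\[
 \E\|\overline Y\|^2=\frac{m_0}k+\Bigl(1-\frac1k\Bigr)m_{2t}\le m_{2t}+\frac{2m_0}k.
\]
Cauchy--Schwarz now gives $m_{2t}/m_0\ge(m_t/m_0)^2-2/k$. For $a\in[0,1]$ and $b\ge0$, every real $\gamma\ge a-b$ satisfies $\gamma^2\ge a^2-2b$. Induction over powers of two $t$ therefore yields $m_t/m_0\ge(1-\eta)^t-2(t-1)/k$. Since $(1-\eta)^T\ge e^{-2\eta T}\ge n^{-\nu/8}$, we obtain
\begin{equation}\label{eq:lower}
 m_T\ge n^{-\nu/8}m_0-\frac{2TB^2}k.
\end{equation}

For the upper bound, fix $x,y$ and an orthogonal matrix $O$. The expectation of $\ip{Y_x}{OY_y}$ would be zero if the two labels were independent. Its actual expectation is thus at most $B^2\dep(x,y)$. By Cauchy--Schwarz and the spreading assumption,
\begin{equation}\label{eq:upper}
 m_T\le B^2\,\E_{x,y\sim\rho}\bigl[g_{x,T}(y)\dep(x,y)\bigr]\le B^2n^{\nu/8}\Delta(\rho).
\end{equation}
Together, \eqref{eq:lower} and~\eqref{eq:upper} give $m_0\le B^2\Gamma(\rho)$.
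\end{proof}

A quantile depends on the extra variable $\xi_x$ as well as on the label. The following consequence accounts for this.

\begin{corollary}\label{cor:scalar}
Let $Z_x$ be a real function of $(X_x,\xi_x)$ with $\E Z_x=0$, $\E Z_x^2=1$, and $|Z_x|\le2$. Then
\[
 \sum_ec_e\,\E(Z_u-Z_v)^2\ge4\eta\Bigl(\sum_ec_e-\Gamma(\rho)\Bigr).
\]
\end{corollary}
\begin{proof}
Put $Y_x\coloneqq\E[Z_x\mid X_x]$ and $s_x\coloneqq\E Y_x^2\le1$. Given the labels, $Z_u$ and $Z_v$ are independent, so $\E(Z_u-Z_v)^2=\E(Y_u-Y_v)^2+(1-s_u)+(1-s_v)$. Apply Theorem~\ref{thm:correlation} with $B=2$ and $O_e=1$. Using $\rho\ge2d$ and $2\eta\le1$, we get
\begin{align*}
 \sum_ec_e\,\E(Z_u-Z_v)^2
 &\ge\eta\sum_x\rho(x)s_x-4\eta\Gamma(\rho)+\sum_xd(x)(1-s_x)\\
 &\ge2\eta\sum_xd(x)-4\eta\Gamma(\rho).
\end{align*}
Finally, $\sum_xd(x)=2\sum_ec_e$.
\end{proof}

\section{The Algorithm and Its Analysis}\label{sec:algorithm}
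We now prove Theorems~\ref{thm:main} and~\ref{thm:ug}. We first relate the advantage of independent rounding to the quantiles. We then state the ordering algorithm, and finally adapt it to unique games.

Given $\alpha$, take $T$ from~\eqref{eq:T}. Since $T\le50\alpha^{-1}\log(12/\nu)\log n$, the choice
\begin{equation}\label{eq:etachoice}
 \eta\coloneqq\frac{\alpha\nu}{800\log(12/\nu)}
\end{equation}
satisfies~\eqref{eq:eta}.

\subsection{The advantage of independent rounding}
Use the notation of Section~\ref{sec:quantiles}. For an arc $e=(u,v)$, draw the labels of $u$ and $v$ independently from their marginals, and break a tie by a fair coin. Let $1/2+a_e$ be the probability that $u$ comes before $v$.

\begin{lemma}[Quantile estimate]\label{lem:advantage}
For every family of level at least two and every arc $e=(u,v)$,
\[
 a_e\ge\frac12\,\E|U_u-U_v|-2\varepsilon_e.
\]
\end{lemma}
\begin{proof}
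The experiment is equivalent to comparing independent copies of $\widetilde X_u$ and $\widetilde X_v$. So $A\coloneqq F_u(\widetilde X_v)$ has expectation $1/2+a_e$. We compare $A$ with both quantiles under the joint law given by the family. Both $A-U_u$ and $A-U_v$ have expectation $a_e$.

If $X_u<X_v$, then $A\ge U_u$ because $F_u$ is nondecreasing. So the negative part of $A-U_u$ has expectation at most $\varepsilon_e$. Next, for every real $x$,
\[
 F_v(x)-F_u(x)\le\Pr[\widetilde X_v\le x<\widetilde X_u]\le\varepsilon_e.
\]
Taking $x=\widetilde X_v$ gives $A-U_v\ge-\varepsilon_e$. Thus $\E|A-U_u|$ and $\E|A-U_v|$ are each at most $a_e+2\varepsilon_e$. The triangle inequality completes the proof.
\end{proof}

\subsection{The ordering algorithm}\label{sec:ordering}
\paragraph{The algorithm.}
Set $q=n$ and $\alpha=1/32$.
\begin{enumerate}
\item Compute a family of level $2k+1$ that minimizes $\sum_ew_e\varepsilon_e$.
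\item Sample the partition of Lemma~\ref{lem:partition}.
\item For each part, with density $f$, condition a fresh copy of the family with respect to $\rho^f$. Each vertex of the part draws a label independently from its conditioned marginal. Sort the part by these labels, breaking ties uniformly at random.
\item Concatenate the parts in a uniformly random order. Return this ordering or its reverse, whichever has larger value.
\end{enumerate}

\paragraph{The value of the ordering.}
Put $\varepsilon^*\coloneqq1-\opt(G)$, so that $\sum_ew_e\varepsilon_e\le\varepsilon^*$. We analyze the ordering before the possible reversal. An arc that is not internal is forward with probability $1/2$.

For a conditioned family, put $Z_x\coloneqq\sqrt{12}\,(U_x-1/2)$. These variables satisfy the hypotheses of Corollary~\ref{cor:scalar}. Let $\psi_e(f)\ge0$ be the average of $\E(Z_u-Z_v)^2$ over conditioning with respect to $\rho^f$. Since $(Z_u-Z_v)^2\le12|U_u-U_v|$, Lemmas~\ref{lem:advantage} and~\ref{lem:conditioning} show that an internal arc in a part with density $f$ is forward with probability at least
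\[
 \frac12+\frac{\psi_e(f)}{24}-2\varepsilon_e.
\]
By the lower bound in Lemma~\ref{lem:partition}, the expected value is at least
\[
 \frac12+\frac16\,\E\sum_ec_e^f\psi_e(f)-2\varepsilon^*.
\]
Corollary~\ref{cor:scalar} and~\eqref{eq:error} give $\sum_ec_e^f\psi_e(f)\ge4\eta(C(f)-o(1))$ for every possible $f$. Theorem~\ref{thm:weights} gives $\E C(f)\ge1/32$. The expected value is therefore at least
\begin{equation}\label{eq:value}
 \frac12+\frac{2\eta}3\Bigl(\frac1{32}-o(1)\Bigr)-2\varepsilon^*
 \ge\frac12+\frac\eta{50}-2\varepsilon^*.
\end{equation}

\paragraph{Approximation ratio and running time.}
If $\varepsilon^*\le\eta/200$, then~\eqref{eq:value} is at least $1/2+\eta/100$. Otherwise we use the fact that the better of an ordering and its reverse has value at least $1/2$, and
\[
 \Bigl(\frac12+\frac\eta{400}\Bigr)\opt(G)
 \le\frac12\Bigl(1+\frac\eta{200}\Bigr)\Bigl(1-\frac\eta{200}\Bigr)\le\frac12.
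\]
In both cases the ratio is at least $1/2+\eta/400$, and $\eta=\Omega(\nu/\log(1/\nu))$ by~\eqref{eq:etachoice}.

The linear program and the conditioning take time $n^{O(k)}=\exp(O(n^\nu\log^2n))$. The partition takes expected polynomial time. Running the algorithm with $\nu/2$ in place of $\nu$ proves Theorem~\ref{thm:main}.

\subsection{Unique games}\label{sec:ug}
Put $\zeta\coloneqq\varepsilon\log(12/\nu)/\nu$. We may assume $\zeta<1$, and we set $\alpha\coloneqq\zeta^{2/3}$. Run the first three steps of Section~\ref{sec:ordering} with labels in $[q]$, without sorting, and return the sampled labels. The running time is $(nq)^{O(k)}$, as required.

Fix a density $f$ and a family conditioned with respect to $\rho^f$, with violation probabilities $\varepsilon'_e$. Let $\mathbf e_a\in\mathbb R^q$ be the basis vector of label $a$. Let $O_e$ be the permutation matrix for which $e$ is satisfied exactly when $\mathbf e_{X_u}=O_e\mathbf e_{X_v}$. Define
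\[
 p_x\coloneqq\E\mathbf e_{X_x},\qquad Y_x\coloneqq\mathbf e_{X_x}-p_x,\qquad
 s_x\coloneqq\E\|Y_x\|^2=1-\|p_x\|^2.
\]
Then $\|Y_x\|^2\le2$ and
\begin{equation}\label{eq:ugsplit}
 2\varepsilon'_e=\E\|\mathbf e_{X_u}-O_e\mathbf e_{X_v}\|^2
 =\|p_u-O_ep_v\|^2+\E\|Y_u-O_eY_v\|^2.
\end{equation}
Independent rounding violates $e$ with probability
\[
 b_e\coloneqq1-\ip{p_u}{O_ep_v}
 =\frac{s_u+s_v+\|p_u-O_ep_v\|^2}2\le\frac{s_u+s_v}2+\varepsilon'_e.
\]
Theorem~\ref{thm:correlation} and~\eqref{eq:ugsplit} give $\sum_x\rho^f(x)s_x\le(2/\eta)\sum_ec_e^f\varepsilon'_e+2\Gamma(\rho^f)$. Since $d\le\rho^f/2$ and $\eta\le1/2$, it follows that
\[
 \sum_ec_e^fb_e\le\frac14\sum_x\rho^f(x)s_x+\sum_ec_e^f\varepsilon'_e
 \le\frac1\eta\sum_ec_e^f\varepsilon'_e+\frac{\Gamma(\rho^f)}2.
\]

Average first over the conditioning and then over $f$. By~\eqref{eq:harmonic}, $\E c_e^f\le w_e/16$, so the right-hand side averages to at most $\varepsilon/(16\eta)+o(1)$. Now apply Lemma~\ref{lem:partition}, counting every arc that is not internal as violated. The expected violated weight is at most
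\[
 8\sqrt\alpha+\frac\varepsilon\eta+o(1)
 =8\sqrt\alpha+\frac{800\zeta}\alpha+o(1)=O(\zeta^{1/3}).
\]
This proves Theorem~\ref{thm:ug}.

\section{Nearly Acyclic Digraphs}\label{sec:robust}
We prove Theorem~\ref{thm:robust} by a recursion of depth $O(1/\nu)$. Each call settles some arcs and divides the others among much smaller vertex sets. We first describe the division, then the rule that settles arcs, and then the recursion. Throughout, $q=n$.

\subsection{Removing small sets}
Fix $0<\delta<1$. In this section, let $T$ be the least power of two with $T\ge2\delta^{-2}\log(2n)$. Then $T\le8\delta^{-2}\log n$, so $\eta\coloneqq\nu\delta^2/128$ satisfies~\eqref{eq:eta}.

\begin{lemma}\label{lem:peeling}
Let $S\subseteq V$ be nonempty, and let $A$ be a set of arcs within $S$. In polynomial time we can partition $S$ into nonempty sets $S_1,\ldots,S_p,R$, where $p\ge0$, with the following properties.
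\begin{enumerate}
\item[(i)] $\mu(S_i)\le n^{-\nu/8}\mu(S)$ for every $i$.
\item[(ii)] The arcs of $A$ that join different sets have total weight at most $8\delta\mu(S)$.
\item[(iii)] The network with distribution $\mu_R$, conductance $w_e/(8\mu(R))$ on each arc of $A$ within $R$, and conductance zero elsewhere is $T$-spread.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $R=S$, and write $(\rho,c)$ for the network in (iii). It is a network by~\eqref{eq:mu}. If it is not $T$-spread, take $x$ with $N_T(x)>n^{\nu/4}$. Since $N_0(x)\le2n$, some $t<T$ has $N_{t+1}(x)/N_t(x)\ge(2n)^{-1/T}\ge1-\delta^2/2$. Put $N\coloneqq N_t(x)>n^{\nu/4}$. By~\eqref{eq:decay}, $\cE(g_{x,t})\le\delta^2N/2$.

Let $g\coloneqq\max\{g_{x,t}-N/4,0\}$. By Markov's inequality, its support has $\rho$-measure at most $4/N\le n^{-\nu/8}$. Also $g^2\ge g_{x,t}^2-Ng_{x,t}/2$, so $\E_\rho g^2\ge N/2$. Truncation does not increase energy, and hence $\cE(g)\le\delta^2\E_\rho g^2$. By Cauchy--Schwarz and $d\le\rho/2$,
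\[
 \sum_ec_e|g_u^2-g_v^2|\le\sqrt{\cE(g)}\Bigl(2\sum_yd(y)g_y^2\Bigr)^{1/2}\le\delta\,\E_\rho g^2.
\]
The left side is the integral over $s>0$ of the conductance across the boundary of $\{g^2>s\}$. The right side is $\delta$ times the integral of $\rho\{g^2>s\}$. So some nonempty level set $S'$ has boundary conductance at most $\delta\rho(S')$. Equivalently, the arcs of $A$ between $S'$ and $R\setminus S'$ have weight at most $8\delta\mu(S')$.

Make $S'$ the next set $S_i$, remove it from $R$, and repeat. Each removed set is a nonempty proper subset of the current $R$, so the process ends with $R$ nonempty. Summing the boundary weights gives (ii).
\end{proof}

\subsection{Windows around the median}
Fix $0<\omega\le1/4$. Given a family, define the \emph{window} of $v$ to be the interval $[x_v^-,x_v^+]$, where
\[
 x_v^{\pm}\coloneqq\min\{x\in[n]:\Pr[X_v\le x]\ge1/2\pm\omega\}.
\]
Both endpoints lie in the support of $X_v$. An arc $(u,v)$ is \emph{settled} if $x_u^+<x_v^-$. Put $Z_v\coloneqq-1$ if $U_v\le1/2$, and $Z_v\coloneqq1$ otherwise. These variables satisfy the hypotheses of Corollary~\ref{cor:scalar}.

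\begin{lemma}\label{lem:unsettled}
If $e=(u,v)$ is not settled, then $\E(Z_u-Z_v)^2\le16(\omega+\varepsilon_e)$.
\end{lemma}
\begin{proof}
Put $x\coloneqq x_v^-\le x_u^+$, and consider the events $J\coloneqq\{X_v\le x\}$ and $K\coloneqq\{X_u\le x-1\}$. By the definition of the windows, $\Pr[J]\ge1/2-\omega$ and $\Pr[K]<1/2+\omega$. On $J\setminus K$ the arc is violated, so $\Pr[J\setminus K]\le\varepsilon_e$. It follows that both $\Pr[J]$ and $\Pr[K]$ are within $\omega+\varepsilon_e$ of $1/2$, and that $\Pr[K\setminus J]\le2\omega+\varepsilon_e$.

Up to null sets, $J=\{U_v\le\Pr[J]\}$ and $K=\{U_u\le\Pr[K]\}$. So $J$ differs from $\{Z_v=-1\}$ on an event of probability at most $\omega+\varepsilon_e$, and the same holds for $K$ and $\{Z_u=-1\}$. Adding these errors to $\Pr[J\setminus K]+\Pr[K\setminus J]$ gives $\Pr[Z_u\ne Z_v]\le4(\omega+\varepsilon_e)$.
\end{proof}

We next move the family into the windows. Let $M$ be the least odd integer with $M\ge\omega^{-3}$. For each small vertex set, draw $M$ independent samples from its local distribution. Give each vertex the median of its $M$ labels, and then clip this median to the window of the vertex. The rule acts on each vertex separately, so it defines a consistent family of the same level. We call it the \emph{median family}.

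\begin{lemma}\label{lem:median}
In the median family, the label of $v$ lies in its window and in the support of the original $X_v$. Each arc $e$ is violated with probability at most $M\varepsilon_e+4e^{-2/\omega}$.
\end{lemma}
\begin{proof}
The new label is one of the sampled labels or an endpoint of the window, which proves the first claim. With probability at least $1-M\varepsilon_e$, all $M$ samples satisfy $X_u<X_v$. The two medians then satisfy the same strict inequality. A single label falls below its window with probability at most $1/2-\omega$, and the same bound holds above. By Hoeffding's inequality, clipping changes a given median with probability at most $2e^{-2M\omega^2}\le2e^{-2/\omega}$. Take a union bound over $u$ and $v$.
\end{proof}

\subsection{The recursive algorithm}
\paragraph{Parameter choices.}
Set
\[
 L\coloneqq\lceil9/\nu\rceil\le10/\nu,\qquad
 \omega\coloneqq\varepsilon^{1/(4L)},\qquad\delta\coloneqq\omega^{1/3}.
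\]
We may assume that $\varepsilon$ is small in terms of $\nu$, since otherwise the guarantee is trivial. In particular, assume $\omega\le1/4$ and $4e^{-2/\omega}\le\omega^{4L}=\varepsilon$. Then $M+1\le\omega^{-4}$.

\paragraph{The algorithm.}
A call receives a vertex set $S$, a set of \emph{active} arcs within $S$, and a family on $S$. It returns a label for each vertex of $S$. The first call receives $V$, $E$, and an optimal family of level $(L+1)k+1$.
\begin{enumerate}
\item Condition the family with respect to $\mu_S$, and compute the windows of the conditioned family.
\item Let $A$ be the set of active arcs that are not settled. Apply Lemma~\ref{lem:peeling} to $S$ and $A$, obtaining $S_1,\ldots,S_p,R$.
\item Give each $v\in R$ the label $x_v^-$. Recurse on each $S_i$, with the arcs of $A$ within $S_i$ as active arcs, and with the median family of the conditioned family restricted to $S_i$.
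\end{enumerate}
At the end, sort $V$ by label and break ties arbitrarily.

By Lemma~\ref{lem:peeling}(i), a call at depth $L$ would have $\mu(S)\le n^{-9/8}<1/(2n)$, which is impossible for nonempty $S$. So calls occur only at depths $0,\ldots,L-1$. Each receives a family of level at least $2k+1$, and the sets at one depth are disjoint.

\paragraph{Settled arcs are forward.}
By induction from the deepest calls, each call returns labels that lie in the supports of its input marginals. Indeed, this holds on $R$ directly, and on each $S_i$ by Lemma~\ref{lem:median}. The same lemma then shows that the returned labels lie in the windows computed by the call. Hence every active arc that is settled in some call is forward in the output.

Call an arc of $A$ \emph{lost} if it lies within none of the sets $S_i$. Every arc is eventually settled or lost, so it remains to bound the lost weight.

\paragraph{The lost weight.}
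Let $\sigma_j$ be the expectation of $\sum_ew_e\varepsilon_e$, where the sum is over the active arcs of all calls at depth $j$, evaluated in their input families. Then $\sigma_0\le\varepsilon$. Lemmas~\ref{lem:conditioning} and~\ref{lem:median} give $\sigma_{j+1}\le M\sigma_j+\varepsilon$. Therefore
\begin{equation}\label{eq:sigma}
 \sigma_j\le(M+1)^j\varepsilon\le\omega^{-4(L-1)}\omega^{4L}\le\omega\qquad(j<L).
\end{equation}

Consider one call, and let $\varepsilon'_e$ denote the violation probabilities after conditioning. The lost arcs that join different sets have weight at most $8\delta\mu(S)$. The other lost arcs lie within $R$. Apply Corollary~\ref{cor:scalar} to the network of Lemma~\ref{lem:peeling}(iii), and use Lemma~\ref{lem:unsettled}. This bounds their weight by
\[
 \frac4\eta\sum_{e\in A}w_e(\omega+\varepsilon'_e)+8\mu(R)\Gamma(\mu_R).
\]
Although $R$ depends on the conditioning, the inclusion $R\subseteq S$ gives
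\[
 \mu(R)^2\Delta(\mu_R)^2=\sum_{x,y\in R}\mu(x)\mu(y)\dep(x,y)^2\le\mu(S)^2\Delta(\mu_S)^2.
\]
Thus $\mu(R)\Gamma(\mu_R)\le\mu(S)\Gamma(\mu_S)$, and~\eqref{eq:error} applies to the right-hand side.

Enlarge the sum over $A$ to all active arcs, take expectations, and sum over the calls at one depth. By~\eqref{eq:sigma}, the expected weight lost at this depth is at most
\[
 8\delta+\frac{8\omega}\eta+o(1)
 =8\delta+\frac{1024\,\omega}{\nu\delta^2}+o(1)=O(\omega^{1/3}/\nu).
\]
Over all $L$ depths, the expected lost weight is $O(\nu^{-2}\varepsilon^{1/(12L)})=O(\nu^{-2}\varepsilon^{\nu/120})$.

\paragraph{Running time.}
There are at most $nL$ calls. Each computes its median family by enumerating $M$-tuples of local labelings, in time $n^{O(MLk)}$. The total time is $\exp(O_{\varepsilon,\nu}(n^\nu\log^2n))$. Running the algorithm with $\nu/2$ in place of $\nu$ proves Theorem~\ref{thm:robust}.

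\end{document}
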